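# A Kiefer–Wolfowitz theorem for Gaussian mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** The nonparametric maximum likelihood estimator (NPMLE) of a Gaussian location mixture is a standard tool of empirical Bayes analysis, but its pointwise limit distribution has been unknown. We find it for every mixing distribution that dominates a density with polynomial tails. Kiefer and Wolfowitz, for decreasing densities, and Balabdaoui and Wellner, for convex densities, compared a constrained estimator with a linear approximation of the data that satisfies the constraint with high probability. Using trigonometric polynomials in place of their splines, we show that the fitted density agrees with the sinc kernel estimator of bandwidth $(\log n)^{-1/2}$ up to $n^{-1/2}(\log n)^{\epsilon}$, uniformly on compact sets. Hence the fitted density and the fitted posterior mean are asymptotically normal, with errors of order $n^{-1/2}(\log n)^{1/4}$ and $n^{-1/2}(\log n)^{3/4}$. The fitted posterior mean is asymptotically efficient, and it yields confidence intervals with no tuning parameter.

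## 1. Introduction: from shape constraints to mixtures

Let $X_1,\dots,X_n$ be a sample with empirical measure $\mathbb P_n$ and empirical distribution function $\mathbb F_n$. For a regular, strictly decreasing density, Kiefer and Wolfowitz [10] proved that the maximum likelihood estimator of the distribution function lies within $O((n^{-1}\log n)^{2/3})$ of $\mathbb F_n$. They deduced that it is asymptotically minimax. Balabdaoui and Wellner [1] obtained the exponent $3/5$ for the least squares estimator of a convex density.

Both proofs pass through a spline interpolant of the integrated data. Its mesh is coarse enough that the interpolant obeys the constraint with high probability. An inequality of Marshall's type [2] then ties the constrained estimator to the interpolant, and only a linear approximation error remains.

We apply this plan to the model
$$X_i=\theta_i+Z_i,\qquad \theta_i\sim G,\quad Z_i\sim N(0,1),$$
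with all variables independent and $G$ unknown. The observations have law $P$ and density $f=\phi*G$, where $\phi$ is the standard normal density. The NPMLE $\widehat G_n$, which goes back to Robbins and to Kiefer and Wolfowitz [9], maximizes the likelihood over all distributions on $\mathbb R$. Put $\widehat f_n=\phi*\widehat G_n$. By Tweedie's formula [3], the posterior mean and its estimator are
$$\delta(x)=E(\theta_1\mid X_1=x)=x+\frac{f'(x)}{f(x)},\qquad \widehat\delta_n(x)=x+\frac{\widehat f_n'(x)}{\widehat f_n(x)}.$$

The existing theory is mainly global. Hellinger rates are due to Ghosal and van der Vaart [4], Zhang [21] and Saha and Guntuboyina [16]. They are within logarithmic factors of $n^{-1/2}$ for light-tailed $G$, and polynomially slower for heavy-tailed $G$. Jiang and Zhang [7] bounded the regret of $\widehat\delta_n$, and Polyanskiy and Wu [15] bounded the number of atoms of $\widehat G_n$.

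Normal limits are known for Poisson mixtures (Lambert and Tierney [13]) and for certain functionals estimable at rate $\sqrt n$ (van de Geer [17]). The functionals $f(x)$ and $\delta(x)$ are not of that kind, and to our knowledge no limit law has been found for $\widehat f_n(x)$ or $\widehat\delta_n(x)$. Ignatiadis and Wager [6] construct confidence intervals for $\delta(x)$ by other means. Recent work on empirical Bayes inference includes Kim and Sen [12], who use a smoothed NPMLE, and Xie [19].

Our linear estimator is classical. Sinc kernels with bandwidth of order $(\log n)^{-1/2}$ were used for normal mixtures by Zhang [20] and Kim [11], and Golubev and Levit [5] proved efficiency of related estimators over analytic classes. We show that maximum likelihood selects this kernel and this bandwidth by itself. Besides the plan of [1, 10], we borrow the use of approximate score equations from [17]. We also borrow two devices from elliptic equations: Caccioppoli's localization and Galerkin approximation.

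## 2. The Gaussian mixture case

The NPMLE is characterized by (Lindsay [14])
$$D(\theta)\equiv\int\frac{\phi(x-\theta)}{\widehat f_n(x)}\,d\mathbb P_n(x)-1\ \begin{cases}\le 0&\text{for all }\theta,\\ =0&\text{for }\widehat G_n\text{-almost all }\theta.\end{cases}\tag{1}$$
Write $\langle x\rangle=1+|x|$. Our only hypothesis plays the part of strict curvature in [1, 10].

**R1.** There are $c_0>0$ and $p>1$ such that $G(A)\ge c_0\int_A\langle\theta\rangle^{-p}d\theta$ for all Borel sets $A$.

No moments or smoothness are required, and $G$ may have atoms. R1 holds for Student and horseshoe priors, and for spike-and-slab priors with a Cauchy or quasi-Cauchy slab [8]. It holds for *any* distribution contaminated by a positive fraction of one of these. It fails for normal, Laplace and compactly supported priors, about which we claim nothing.

Set
$$t=\sqrt{\log n},\qquad S_b(y)=\frac{\sin by}{\pi y},\qquad \widetilde f_n(x)=\frac1n\sum_{i=1}^nS_t(x-X_i).$$

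**Theorem 2.1.** *Under R1, for every integer $j\ge0$, every $M<\infty$ and every $\epsilon>0$,*
$$\sup_{|x|\le M}\big|\widehat f_n^{(j)}(x)-\widetilde f_n^{(j)}(x)\big|=O_p\big(n^{-1/2}(\log n)^{j/2+\epsilon}\big).\tag{2}$$

The standard deviation of $\widetilde f_n^{(j)}(x)$ has the larger order $n^{-1/2}(\log n)^{j/2+1/4}$, so the two estimators share their limit laws.

**Corollary 2.2.** *Under R1, for every $x$,*
$$\frac{\sqrt n\,(\widehat f_n(x)-f(x))}{(\log n)^{1/4}}\to_d N\Big(0,\frac{f(x)}{\pi}\Big),\qquad \frac{\sqrt n\,(\widehat\delta_n(x)-\delta(x))}{(\log n)^{3/4}}\to_d N\Big(0,\frac1{3\pi f(x)}\Big).$$
*The convergence is joint over finitely many distinct points, and all the limits are independent. Moreover, for $x_1<x_2$,*
$$\frac{n}{(\log n)^{3/2}}\int_{x_1}^{x_2}(\widehat\delta_n-\delta)^2f\,dx\to_p\frac{x_2-x_1}{3\pi}.$$

In particular, the interval
$$\widehat\delta_n(x)\pm z_{1-\alpha/2}\,\frac{(\log n)^{3/4}}{\{3\pi n\widehat f_n(x)\}^{1/2}}$$
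covers $\delta(x)$ with probability tending to $1-\alpha$. As in [10], the equivalence also gives an optimality property.

**Corollary 2.3.** *Assume R1, fix $x$, and put $r_n=\sqrt n(\log n)^{-3/4}$ and $\sigma^2=1/(3\pi f(x))$. There are mixing distributions $G_{n,s}$, $s\in\mathbb R$, tending to $G$ in total variation, with posterior means $\delta_{n,s}$, for which the following holds. Let $w\ge 0$ be bounded, continuous, even and nondecreasing on $[0,\infty)$. Then every sequence of estimators $\delta_n^*$ satisfies*
$$\sup_{I\text{ finite}}\ \liminf_{n\to\infty}\ \max_{s\in I}E_{n,s}\,w\big(r_n(\delta_n^*-\delta_{n,s}(x))\big)\ge Ew(\sigma Z_1),$$
*and $\widehat\delta_n(x)$ attains equality.*

To prepare for the proof, put
$$\mu=\widehat G_n-G,\qquad u=\phi*\mu=\widehat f_n-f,\qquad \xi=\mathbb P_n-P,\qquad \omega=\min\{1/f,\ t^{2p}\}.$$
We write $\xi(g)=\int g\,d\xi$. The residual measure and its linearization error are
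$$R=\frac{\mathbb P_n}{\widehat f_n}-dx=\frac{\xi-u\,dx}{\widehat f_n},\qquad \Gamma=R-\omega\,(\xi-u\,dx).$$
Thus $D=\phi*R$. A bar, as in $\bar R$, denotes the primitive of a measure that vanishes at $0$.

Fix $\epsilon\in(0,1/4)$ and a large integer $N$, and define
$$L=t^{1+\epsilon},\qquad \psi(x)=(1+x^2/L^2)^{-N},\qquad (q,r)=\int qr\,\psi\omega\,dx,\qquad \|q\|^2=(q,q).$$
Constants $C,c$ may depend on $G$ and on fixed parameters such as $j,M,\epsilon,N$, but not on $n$. The exponent $B$ depends only on $p$ and may increase from line to line. Pathwise bounds are asserted for large $n$ on the event
$$\Omega_n=\{\|\mathbb F_n-F\|_\infty\le tn^{-1/2}\},$$
where $F$ is the distribution function of $P$. By the Dvoretzky–Kiefer–Wolfowitz inequality, $\Omega_n$ has probability at least $1-2n^{-2}$.

**Main steps.**

**A.** Marshall's lemma is replaced by a consequence of (1): for every bounded $\chi\ge0$,
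$$\int\phi*(\chi\mu)\,dR=\int\chi D\,d\mu=\int\chi|D|\,dG\ge0.\tag{3}$$

**B.** A change of size $n^{-1/2}$ in $f$ at frequency $\lambda$ requires a change of size $n^{-1/2}e^{\lambda^2/2}$ in $G$. Slightly below $\lambda=t$ this is small, so by R1 localized changes of either sign are admissible. The corresponding scores nearly vanish.

**C.** Slightly above $\lambda=t$, the Fourier transform of $u$ is negligible.

**D.** On a window somewhat longer than $L$, only $O(t^{3\epsilon})$ Fourier modes lie between these two ranges. Step A bounds their total energy by their number divided by $n$.

The outcome is the following proposition, proved in Section 3.

**Proposition 2.4.** *If $N$ is large enough, there is a random function $U_0$ with*
$$\|u-U_0\|=O_p(n^{-1/2}t^{2\epsilon}).$$
*It is linear in the noise: $(k,U_0)=\xi(\mathcal Ak)$ for a nonrandom linear map $\mathcal A$ with $\|\mathcal Ak\|_{L^2(P)}\le C\|k\|$ and $\|\mathcal Ak\|_\infty\le t^C\|k\|$.*

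*Proof of Theorem 2.1 assuming Proposition 2.4.* All bounds are uniform in $|x|\le M$, and $K$ denotes an arbitrarily large fixed exponent.

Let $\rho$ be the characteristic function of an even $C^\infty$ probability density on $[-1,1]$, and set $S_\pm=\rho S_{t\pm2}$. Their Fourier transforms take values in $[0,1]$. That of $S_+$ equals $1$ on $[-t-1,t+1]$, and that of $S_-$ vanishes outside $[-t+1,t-1]$. Differentiation and Plancherel's identity give
$$|(S_+-S_-)^{(j)}(y)|+|yS_-^{(j)}(y)|+t^{-1}|S_-^{(j)}(y)|\le Ct^j\langle y\rangle^{-K},\qquad \|(S_--S_t)^{(j)}\|_{L^2}\le Ct^j.\tag{4}$$

Put $k_x(y)=S_-^{(j)}(x-y)$. Multiplying its Fourier transform by $e^{\lambda^2/2}$ and integrating by parts $K$ times shows that
$$k_x=\phi*h_x,\qquad |h_x(\theta)|\le t^Ce^{-t}\sqrt n\,\langle\theta\rangle^{-K}.\tag{5}$$
By Lemma 4.1(iii), $\int k_x\,dR=\int h_xD\,d\theta=o(n^{-1/2})$. Also $\int k_x\,d\Gamma=-\int k_x'\bar\Gamma\,dy=o(n^{-1/2})$, by Lemma 4.1(iv) on $|y|\le t^{3/2}$ and Lemma 4.1(ii) elsewhere. Therefore
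$$\int\omega k_xu\,dy=\xi(\omega k_x)+o(n^{-1/2}).\tag{6}$$

The Fourier transform of $u$ is bounded by $2e^{-\lambda^2/2}$, so
$$u^{(j)}(x)=\int S_+^{(j)}(x-y)u(y)\,dy+o(n^{-1/2}).$$
Define $\Delta_x(y)=S_+^{(j)}(x-y)-f(x)\omega(y)k_x(y)$. R1 gives $f(y)\ge c\langle y\rangle^{-p}$, and hence $|1-f(x)\omega(y)|\le C|x-y|\langle y\rangle^p$. By (4),
$$|\Delta_x(y)|+t^{-1}|\partial_x\Delta_x(y)|\le Ct^j\langle y\rangle^{-K}.$$
Thus $\kappa_x=\Delta_x/(\psi\omega)$ satisfies $\|\kappa_x\|+t^{-1}\|\partial_x\kappa_x\|\le Ct^j$. Now (6) and Proposition 2.4 give
$$u^{(j)}(x)=f(x)\xi(\omega k_x)+(\kappa_x,u)+o(n^{-1/2})=\xi\big(f(x)\omega k_x+\mathcal A\kappa_x\big)+O_p(n^{-1/2}t^{j+2\epsilon}).$$

The bias of $\widetilde f_n^{(j)}$ is at most $\int_t^\infty\lambda^je^{-\lambda^2/2}d\lambda=O(n^{-1/2}t^{j-1})$. It therefore remains to bound $Y(x)=\xi(g_x)$, where
$$g_x=f(x)\omega k_x-S_t^{(j)}(x-\cdot)+\mathcal A\kappa_x.$$
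By the preceding estimates, $g_x$ and $t^{-1}\partial_xg_x$ have $L^2(P)$ norms at most $Ct^j$ and supremum norms at most $t^C$. Rosenthal's inequality gives, for each fixed integer $m\ge1$,
$$EY(x)^{2m}+E(t^{-1}Y'(x))^{2m}\le C(n^{-1/2}t^j)^{2m}.$$
Since $\sup Y^{2m}\le C\int_{-M}^M(Y^{2m}+|Y|^{2m-1}|Y'|)\,dx$, Hölder's inequality yields
$$\sup_{|x|\le M}|Y(x)|=O_p(n^{-1/2}t^{j+1/(2m)}).$$
Taking $m\ge1/(4\epsilon)$ proves (2). □

Several questions remain.

- What is the limit law for normal, Laplace or compactly supported $G$? Step B changes, and we expect the cutoff frequency to change in some of these cases.
- Does the theorem extend to multivariate mixtures? Many more modes lie in the transition range there.
- The relative error in (2) decreases only logarithmically. A second-order variance correction would be useful in practice.

## 3. Comparison with a linear estimator

Put $\Lambda=t^{1+2\epsilon}$ and $\beta=t^{\epsilon-1}$. Let $\mathcal V_-$ and $\mathcal V_+$ be the spaces of real trigonometric polynomials of period $\Lambda$ with frequencies at most $t-\beta$ and $t+2\beta$, respectively. Then
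$$\dim\mathcal V_+-\dim\mathcal V_-\le C\Lambda\beta=Ct^{3\epsilon}.\tag{7}$$
Since $\psi\omega\ge t^{-C}$ on a period, Parseval's identity shows that the Fourier coefficients of $q\in\mathcal V_+$ satisfy
$$\sum_\lambda|c_\lambda|\le t^C\|q\|.\tag{8}$$

Let $\mathcal B\supset\mathcal V_+$ consist of the real functions $q(x)=\int e^{i\lambda x}\nu(d\lambda)$ with $\nu$ a finite complex measure on $[-4t,4t]$. Each such $q$ equals $\phi*h$, where $h(\theta)=\int e^{i\lambda\theta+\lambda^2/2}\nu(d\lambda)$. Define
$$Tq=\phi*(\psi h),\qquad a(q,r)=\int\omega\,(Tq)\,r\,dx,\qquad \ell(q)=\xi(\omega Tq).$$
By Lemma 4.2, for $q\in\mathcal B$ and any $r$ of finite norm,
$$|a(q,r)-(q,r)|\le\tfrac12\|q\|\|r\|.\tag{9}$$
Because $\omega f\le1$ and $\psi\le1$, the same lemma gives
$$\|\omega Tq\|_{L^2(P)}\le\|Tq/\psi\|\le2\|q\|.\tag{10}$$

The first lemma is step C. Let $u_b$ be $u$ with its Fourier transform truncated to $[-b,b]$, so that $\|u-u_b\|_\infty\le Ce^{-b^2/2}$. Write $\gamma=n^{-1/2}t^{B-N\epsilon}$.

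**Lemma 3.1.** *If $N$ is large, there is a random $U\in\mathcal V_+$ such that*
$$\|u-U\|+\|u_{4t}-U\|+\|\bar\Gamma\|\le C\gamma,\qquad \|U\|+\|\bar R\|\le Ct^Bn^{-1/2}.$$

*Proof.* Let $\varphi$ be a real Schwartz function with integral $1$ and spectrum in $[-1,1]$. Set $\zeta=1_{[-\Lambda/4,\Lambda/4]}*\{\beta\varphi(\beta\,\cdot)\}$ and
$$U(x)=\sum_{i\in\mathbb Z}(\zeta u_{t+\beta})(x+i\Lambda).$$
The spectrum of $\zeta u_{t+\beta}$ lies in $[-t-2\beta,t+2\beta]$, so $U\in\mathcal V_+$ by Poisson summation.

The function $\zeta$ is bounded. Since $\Lambda\beta=t^{3\epsilon}$, for every $K$ we have
$$|1-\zeta(x)|\le Ct^{-K}\ \ (|x|\le\Lambda/8),\qquad |\zeta(x)|\le C(\beta|x|)^{-K}\ \ (|x|\ge\Lambda/2).$$
Also $\|u-u_{t+\beta}\|_\infty\le Cn^{-1/2}e^{-t^\epsilon}$. Lemma 4.1 now gives $\|U\|_\infty\le Ct^Bn^{-1/2}$.

It also shows that each of $u-U$, $u_{4t}-U$ and $\bar\Gamma$ is bounded by $Cn^{-1/2}(t\langle x\rangle)^B$ everywhere, and by $Cn^{-1/2}t^{-K}$ on $|x|\le\Lambda/8$ for every $K$. Finally, $\omega\le t^{2p}$, and for $N\ge B+1$,
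$$\int\langle x\rangle^{2B}\psi\le CL^{2B+1},\qquad \int_{|x|>\Lambda/8}\langle x\rangle^{2B}\psi\le C\Lambda^{2B+1}t^{-2N\epsilon}.$$
These bounds, with Lemma 4.1(ii) for $\bar R$, give the claims after $B$ is enlarged. □

The next lemma contains steps B and A.

**Lemma 3.2.** *If $N$ is large, then*
$$|\ell(q)-a(q,U)|\le C\gamma\|q\|\quad(q\in\mathcal V_-),\qquad \ell(U)-a(U,U)\ge-C/n.$$

*Proof.* Let $q\in\mathcal B$, and let $H$ be $R$ or $\Gamma$. Integration by parts, Lemma 4.2 and $\omega\ge1$ give
$$\Big|\int Tq\,dH\Big|\le\|(Tq)'/\psi\|\,\|\bar H\|\le Ct\|q\|\|\bar H\|.\tag{11}$$
By the definition of $\Gamma$, we have $\int Tq\,dR=\ell(q)-a(q,u)+\int Tq\,d\Gamma$. So (9), (11) and Lemma 3.1 imply
$$\Big|\int Tq\,dR-\ell(q)+a(q,U)\Big|\le C\gamma\|q\|.\tag{12}$$

If $q=\phi*h\in\mathcal V_-$, then (8) gives
$$\|h\|_\infty\le e^{(t-\beta)^2/2}t^C\|q\|\le C\sqrt n\,e^{-t^\epsilon}t^C\|q\|.$$
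By Lemma 4.1(iii),
$$\Big|\int Tq\,dR\Big|=\Big|\int\psi hD\,d\theta\Big|\le n^{-1/2}e^{-t^\epsilon}t^C\|q\|\le\gamma\|q\|.$$
Together with (12), this proves the first ass|ertion.

For the second, apply (3) with $\chi=\psi$. By Lemmas 4.2 and 4.1(i), and then by (11) and Lemma 3.1,
$$0\le\int\phi*(\psi\mu)\,dR=\int Tu_{4t}\,dR+O(n^{-7})=\int TU\,dR+O(\gamma t^Bn^{-1/2}).$$
Now use (12) with $q=U$. Since $B$ does not depend on $N$, we can choose $N$ so that $\gamma t^B\le n^{-1/2}$. □

*Proof of Proposition 2.4.* By (9), there is a unique $U_0\in\mathcal V_-$ with
$$a(q,U_0)=\ell(q)\qquad\text{for all }q\in\mathcal V_-.$$
This function takes the place of the spline interpolant in [1].

Given $k$, let $q_k\in\mathcal V_-$ solve $a(q_k,r)=(k,r)$ for all $r\in\mathcal V_-$. Then $\|q_k\|\le2\|k\|$ and
$$(k,U_0)=a(q_k,U_0)=\xi(\omega Tq_k).$$
So we may take $\mathcal Ak=\omega Tq_k$. Its $L^2(P)$ bound follows from (10). Its supremum bound follows from (8) and Lemma 4.2.

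Put $v=U-U_0$ and $\ell_1(q)=\ell(q)-a(q,U_0)$. The functional $\ell_1$ vanishes on $\mathcal V_-$. Let $(e_i)$ be a nonrandom orthonormal basis of $\mathcal V_+\ominus\mathcal V_-$, and put $W^2=\sum_i\ell_1(e_i)^2$. Then $|\ell_1(v)|\le W\|v\|$. Moreover,
$$\ell_1(e_i)=\xi\big(\omega Te_i-\mathcal A(Te_i/\psi)\big)$$
has mean zero and variance at most $C/n$. By (7), $EW^2\le Ct^{3\epsilon}/n$.

Expanding $U=U_0+v$ gives
$$\ell(U)-a(U,U)=\ell_1(v)-a(v,v)-a(U_0,v).$$
By the first part of Lemma 3.2,
$$|a(U_0,v)|=|a(U_0,U)-\ell(U_0)|\le C\gamma(\|U\|+\|v\|).$$
The second part of that lemma, Lemma 3.1 and (9) therefore yield
$$\tfrac12\|v\|^2\le(W+Cn^{-1/2})\|v\|+C/n.$$
Hence $\|v\|=O_p(n^{-1/2}t^{3\epsilon/2})$. Since $\|u-U\|\le Cn^{-1/2}$, the proposition follows. □

## 4. Appendix 1: technical lemmas

Every Gaussian mixture density $g$ satisfies
$$(g'/g)^2\le2\log(\phi(0)/g).\tag{13}$$
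This inequality, used in [7], is Jensen's inequality for the posterior mean of $e^{(x-\theta)^2/2}$.

**Lemma 4.1.** *There is $B=B(p)$ such that, on $\Omega_n$ and for large $n$:*

1. *(i) $|R|([x,x+1])\le C$ for all $x$;*
2. *(ii) $|u|+|u'|+|\bar R|+|\bar\Gamma|\le n^{-1/2}(t\langle x\rangle)^B$ for all $x$;*
3. *(iii) $\int|D(\theta)|\langle\theta\rangle^{-B}d\theta\le t^B/n$;*
4. *(iv) $|\bar\Gamma(x)|\le t^B/n$ for $|x|\le t^{3/2}$.*

*Proof.* From $D(y)\le0$ we get
$$\phi(1)\int_{[y-1,y+1]}\widehat f_n^{-1}\,d\mathbb P_n\le1,\tag{14}$$
which proves (i).

*A lower bound for $\widehat f_n$.* Put $\eta=1/(4p)$. For $|y|\le n^\eta$, R1 and the definition of $\Omega_n$ give $\mathbb P_n[y-1,y+1]\ge c\langle y\rangle^{-p}$. By (14), $\widehat f_n(x)\ge c\langle y\rangle^{-p}$ for some $x$ with $|x-y|\le1$. For such $x$ we have $\phi(x-\theta)^2\le C\phi(y-\theta)$, so $\widehat f_n(x)^2\le C\widehat f_n(y)$. With (13), this gives
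$$\widehat f_n(y)\ge c\langle y\rangle^{-2p},\qquad |\widehat f_n'(y)|\le Ct\widehat f_n(y)\qquad(|y|\le n^\eta).\tag{15}$$

*A localized error.* Fix $A\ge t^9$ with $10At^2+1\le n^\eta$. Put
$$s=1/A,\qquad \chi(\theta)=1/\cosh(s\theta),\qquad w=\phi*(\chi\mu).$$
Then $|w|\le C\chi$. Completing the square gives the exact identity
$$u(x)=\tfrac12e^{s^2/2}\{e^{sx}w(x+s)+e^{-sx}w(x-s)\}.\tag{16}$$

Fourier inversion gives $\|w^{(m)}\|_\infty\le2\sqrt{m!}$. So on $I_x=[x-1/t,x+1/t]$, the Taylor polynomial of $w$ at $x$ of degree $m=\lceil t^2\rceil$ approximates $w$ within $n^{-11}$. A polynomial $Q$ of degree $m$ on an interval $I$ satisfies the inequalities of Nikolskii and Markov,
$$\sup_I|Q|\le(m+1)|I|^{-1/2}\|Q\|_{L^2(I)},\qquad \sup_I|Q'|\le2m^2|I|^{-1}\sup_I|Q|.$$
Hence
$$|w(x)|+|w'(x)|\le t^8\|w\|_{L^2(I_x)}+n^{-10}.\tag{17}$$

Let $J=[-10At^2,10At^2]$, and let $J'$ be $J$ enlarged by $1/2$ at each end. Put
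$$\varrho=\frac1{\chi\widehat f_n},\qquad V^2=\int_Jw^2\varrho,\qquad V_1^2=\int_{J'}w'^2\varrho.$$
Within distance $1$ of $J$, (15) gives $|\varrho'|\le Ct\varrho$ and $\varrho\le Cn^{21/2}$. Outside $J$ we have $\chi\le2n^{-10}$. Squaring and integrating (17) therefore yields
$$V_1\le t^8V+n^{-4}.$$

*The energy inequality.* We split $\int w\,dR$ into three terms. First, by (i), the integral outside $J$ is $O(n^{-9})$. Second, by (16),
$$\int_J\frac{wu}{\widehat f_n}\ge V^2-C\int_{-s}^s\!\int_J|w(x)w'(x+y)|\varrho(x)\,dx\,dy\ge V^2-CsVV_1.$$
Third, $\int_J\chi/\widehat f_n\le CA^{2p+1}$ by (15). Integration by parts and the Cauchy–Schwarz inequality then give
$$\Big|\int_J\frac w{\widehat f_n}\,d\xi\Big|\le Ctn^{-1/2}\{(V_1+tV)A^{p+1/2}+n^{-9}\}.$$
Since $st^8\le1/t$, identity (3) implies
$$\int\chi|D|\,dG+\tfrac12V^2\le Ct^9A^{p+1/2}n^{-1/2}V+n^{-3}.$$
So the left side is at most $CA^{2p+3}/n$. By R1, (16) and (17),
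$$\int_{-A}^A|D|\le A^B/n,\qquad \sup_{|x|\le A}(|u|+|u'|)\le A^Bn^{-1/2}.\tag{18}$$

If $10At^2+1>n^\eta$, then (18) holds for large enough $B$ simply because $D$, $u$ and $u'$ are bounded. Thus (18) holds for all $A\ge t^9$. This proves (ii) for $u$ and $u'$, and summing over dyadic $A$ proves (iii).

*The primitives.* For $|x|\le n^\eta$, integrate $R=(\xi-u\,dx)/\widehat f_n$ by parts and use (15) and (18). For larger $|x|$ use (i). This proves (ii) for $\bar R$. The bound for $\bar\Gamma$ follows in the same way, since $\omega\le t^{2p}$ and $|\omega'|\le t^{4p}$.

On $|x|\le t^{3/2}$ we have $\omega=1/f$, so
$$\Gamma=-\frac{u}{f\widehat f_n}\,(\xi-u\,dx).$$
The prefactor and its derivative are at most $t^Bn^{-1/2}$ there. One more integration by parts proves (iv). □

**Lemma 4.2.** *For $q\in\mathcal B$ and large $n$,*
$$\|Tq/\psi-q\|\le C(t/L)\|q\|,\qquad \|(Tq)'/\psi\|\le Ct\|q\|.$$
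*Moreover, $|Te^{i\lambda\cdot}|\le C\psi$ for $|\lambda|\le4t$, and $|\phi*(\psi\mu)-Tu_{4t}|\le Cn^{-8}\psi$.*

*Proof.* We first prove a weighted Bernstein inequality. By (13), $|\omega'|\le C\sqrt{\log t}\,\omega$ almost everywhere, so $\omega(x+y)/\omega(x)$ is bounded for $|y|\le t^{-1/2}$. For larger $|y|$ this ratio is at most $t^{2p}\le(t|y|)^{4p}$. Also $\psi(x+y)\le C\psi(x)(1+|y|/L)^{2N}$. Hence
$$(\psi\omega)(x+y)\le C(1+t|y|)^{2N+4p}(\psi\omega)(x).$$
Choose a Schwartz function $\Phi$ whose Fourier transform is $i\lambda$ on $[-4,4]$. Then $q'=q*\{t^2\Phi(t\,\cdot)\}$, and Minkowski's inequality gives $\|q'\|\le Ct\|q\|$. Since $q'\in\mathcal B$, iteration gives
$$\|q^{(m)}\|\le(Ct)^m\|q\|.\tag{19}$$

For real $x$ and complex $z$ with $|z|\le L/2$, we have $|\psi(x+z)|\le4^N\psi(x)$. By Cauchy's estimates, $\Psi=\phi*\psi$ therefore satisfies
$$|\Psi^{(m)}|\le Cm!\,(2/L)^m\psi,\qquad |\Psi-\psi|\le C\psi/L.$$
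For $|\lambda|\le4t$, a shift of contour gives
$$(Te^{i\lambda\cdot})(x)=e^{i\lambda x}E\psi(x+Z_1+i\lambda)=e^{i\lambda x}\sum_{m\ge0}\frac{\Psi^{(m)}(x)(i\lambda)^m}{m!}.$$
This is bounded by $C\psi(x)$, and it shows that $Tq=\sum_m\Psi^{(m)}q^{(m)}/m!$. Apply (19) to this series and to its termwise derivative. As $t/L\to0$, the two norm bounds follow.

Finally, write $\mathcal F\mu(\lambda)=\int e^{-i\lambda\theta}d\mu(\theta)$. By Parseval's identity,
$$\phi*(\psi\mu)(x)-Tu_{4t}(x)=\frac1{2\pi}\int_{|\lambda|>4t}\mathcal F\mu(\lambda)\int\phi(x-\theta)\psi(\theta)e^{i\lambda\theta}\,d\theta\,d\lambda.$$
Shifting the inner contour by $4it\,\mathrm{sign}(\lambda)$ bounds the inner integral by $C\psi(x)e^{8t^2-4t|\lambda|}$. Since $|\mathcal F\mu|\le2$, the last claim follows. □

## 5. Appendix 2: proofs of the corollaries

*Proof of Corollary 2.2.* Put $g_{j,x}=t^{-j-1/2}S_t^{(j)}(x-\cdot)$ and $\mathbb Z_{j}(x)=\sqrt n\,\xi(g_{j,x})$. By Theorem 2.1 and the bias bound in its proof,
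$$\sqrt n\,t^{-j-1/2}u^{(j)}(x)=\mathbb Z_j(x)+o_p(1)$$
uniformly on compact sets. We have $\|g_{j,x}\|_\infty\le C\sqrt t$ and $Pg_{j,x}\to0$. Also
$$P(g_{j,x}g_{l,y})=\int S_1^{(j)}(z)\,S_1^{(l)}(z+t(y-x))\,f(x-z/t)\,dz.$$
This tends to $f(x)\int S_1^{(j)}S_1^{(l)}$ if $x=y$. It tends to $0$ otherwise, because distant translates converge weakly to zero in $L^2$. By Plancherel's identity,
$$\int S_1^2=\frac1\pi,\qquad \int S_1'^2=\frac1{3\pi},\qquad \int S_1S_1'=0.$$
Lindeberg's theorem and the identity $\widehat\delta_n-\delta=(u'-uf'/f)/\widehat f_n$ give the stated limit laws.

The same identity shows that the normalized integral equals $\int_{x_1}^{x_2}\mathbb Z_1^2/f\,dx+o_p(1)$. The moments of $\mathbb Z_1(x)$ of each fixed order are uniformly bounded, by Rosenthal's inequality. Hence $E\mathbb Z_1(x)^2\to f(x)/(3\pi)$, and the covariance of $\mathbb Z_1(x)^2$ and $\mathbb Z_1(y)^2$ tends to zero for $x\ne y$. Dominated convergence and Chebyshev's inequality finish the proof. □

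*Proof of Corollary 2.3.* Take $j=1$ in (5), and put $k=t^{-3/2}k_x$ and $h=t^{-3/2}h_x$. Then $\int h=\int k=0$. By (5) and R1,
$$G_{n,s}=G+sn^{-1/2}h\,d\theta$$
is a probability measure for each fixed $s$ and all large $n$, and it tends to $G$ in total variation. Its marginal density is $f+sn^{-1/2}k$.

By (4), $\|k/f\|_\infty\le t^C$ and $P(k/f)^2\to\sigma^2$. The log likelihood ratio against $G$ is therefore
$$s\sqrt n\,\xi(k/f)-s^2\sigma^2/2+o_p(1),\qquad \sqrt n\,\xi(k/f)\to_dN(0,\sigma^2).$$
Since $k(x)=0$ and $k'(x)\sim t^{3/2}/(3\pi)$, we have $r_n(\delta_{n,s}(x)-\delta(x))\to s\sigma^2$. The lower bound is now the Hájek–Le Cam local asymptotic minimax theorem [18, Theorem 3.11.5].

The preceding proof and (4) give
$$r_n(\widehat\delta_n(x)-\delta(x))=\sqrt n\,\xi(k/f)+o_p(1).$$
By Le Cam's third lemma, $r_n(\widehat\delta_n(x)-\delta_{n,s}(x))\to_dN(0,\sigma^2)$ under $G_{n,s}$ for every $s$. This gives equality. □
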